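\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathfrak L}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ve}{\varepsilon}
\newcommand{\oh}{O(h^\infty)}

\title{BOHR-SOMMERFELD RULES AT ALL NON-DEGENERATE SINGULAR FIBRES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain Bohr-Sommerfeld rules near any compact non-degenerate singular fibre of a semi-classical completely integrable system, in any dimension and in the $C^\infty$ category. The rules form a linear system of fixed size, built from regularised actions and Gamma functions. They give the joint spectrum modulo $\oh$, with multiplicities, in a fixed neighbourhood of the critical value. This settles in particular the hyperbolic-hyperbolic case. For a fibre with one such point, the rules say that two commuting unitary $4\times4$ matrices have a common fixed vector.
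\end{abstract}

\section*{Introduction}

Let $P=(P_1,\dots,P_n)$ be commuting self-adjoint $h$-pseudo-differential operators on a manifold of dimension $n$. Let $F$ be their joint principal symbol, and suppose that $\Lambda=F^{-1}(0)$ is compact. If $0$ is a regular value, the joint spectrum near $0$ obeys the usual Bohr-Sommerfeld rules \cite{colinII,AC}. We allow $\Lambda$ to contain singular points, provided they are non-degenerate in the sense of Eliasson. Each of them is then a product of regular, elliptic, hyperbolic and focus-focus blocks.

For elliptic singularities, see \cite{colinII,survey}. Three other kinds of fibres have been quantised. Colin de Verdi\`ere and Parisse \cite{CP2,CP3} treated saddle points for $n=1$, and Le Floch \cite{LF} extended this to Toeplitz operators. V\~u Ng\d oc \cite{focus} treated the focus-focus fibre for $n=2$. Colin de Verdi\`ere and V\~u Ng\d oc \cite{CV} treated transversally hyperbolic circles for $n=2$; their paper is our starting point. For general Williamson types there are normal forms and local solutions near a point \cite{fn} or an orbit \cite{TZ}. The survey \cite{survey} lists the elliptic-hyperbolic and hyperbolic-hyperbolic fibres as the cases left for $n=2$, and presents the second as an open problem. We know of no later solution.

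Our main result, Theorem \ref{main}, covers all these fibres and all their analogues in higher dimension. Let $\nu$ be the number of orbits of the joint flow that are open in $\Lambda$. We construct a matrix $\M(E,h)$ with $\nu$ columns. Let $s_1\le\dots\le s_\nu$ be its singular values, and put $s_k=1$ for $k>\nu$. Let $d_1\le d_2\le\cdots$ be the distances from $E$ to the joint eigenvalues, counted with multiplicity. Then, for $E$ in a fixed neighbourhood of $0$,
\[
\min(1,d_k/h)\quad\text{and}\quad\min(1,s_k)
\]
bound each other, up to a factor $C|\log h|^C$ and an error $\oh$. We assume nothing about the topology of $\Lambda$, and we do not need Zung's non-splitting condition \cite{zung}. Compared with \cite{CV}, the dimension and the types of the singular points are arbitrary, and the criterion for existence of a solution is replaced by a two-sided estimate that counts eigenvalues.

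The reason why such rules exist is an extension property (Theorem \ref{abstract}): a point with two or more hyperbolic or focus-focus blocks imposes no condition of its own. The only special functions in $\M$ are therefore those of \cite{CP3} and \cite{focus}. We borrow the sheaf point of view from \cite{focus}, and from \cite{CV} the use of half-spaces to handle flat functions and the interpretation of the phases as regularised actions. The flux argument of Section \ref{sec:sol} is in the spirit of \cite{HS}.

We do not treat degenerate singularities, Toeplitz operators, or the non-self-adjoint lower order terms allowed in part of \cite{CV}. We do not determine the best power of $|\log h|$. Some power is needed, since for $n=1$ the level spacing at a saddle is of order $h/|\log h|$ \cite{CP2}.

\section{Classics}

This section describes the orbits in $\Lambda$ and the functions commuting with $F$ near a point of $\Lambda$.

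\subsection{Notations}

The manifold $X$ is compact or is $\R^n$. The Hamiltonian vector field of $f$ is $\X_f=\partial_\xi f\,\partial_x-\partial_xf\,\partial_\xi$. The joint flow of $F=(p_1,\dots,p_n)$ on $T^*X$ is $\varphi_t$, $t\in\R^n$.

A \emph{model} is a map $q=(q_1,\dots,q_n)$ on $T^*\R^n$ that is a product of the following blocks:
\[
\begin{array}{lll}
\text{regular:}&T^*\R,&q_a=\xi;\\
\text{elliptic:}&T^*\R,&q_a=(x^2+\xi^2)/2;\\
\text{hyperbolic:}&T^*\R,&q_a=x\xi;\\
\text{focus-focus:}&T^*\R^2,&q_a=x\cdot\xi,\quad q_{a'}=x_1\xi_2-x_2\xi_1.
\end{array}
\]
We write $\X_a$ for $\X_{q_a}$. The last two blocks, and their index $a$, are called \emph{dilating}: the flow of $q_a$ is $(e^tx,e^{-t}\xi)$, with $x,\xi\in\R^d$ and $d=1$ or $2$. The elliptic indices and the indices $a'$ are called \emph{discrete}; their flows are $2\pi$-periodic. The \emph{box} $B_\rho$ is given by $x^2+\xi^2<\rho^2$ in the elliptic blocks and by $|x|,|\xi|<\rho$ in the others. In a regular block we also allow it to be centred at any point of the $x$-axis.

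A \emph{chart} at $m\in\Lambda$ is a symplectic identification of a neighbourhood of $m$ with a box centred at $m$, in which
\begin{equation}\label{L}
\{p_j,q_a\}=0,\qquad dF=L\,dq,
\end{equation}
with $L$ a smooth invertible matrix.

\medskip\noindent\textbf{Hypothesis.} \emph{There is a chart at every point of $\Lambda$.}\medskip

This holds when all singular points of $\Lambda$ are non-degenerate. Indeed, Eliasson's theorem (\cite{El}; see \cite[Theorem 2.1]{MZ} for the version with parameters, and also \cite{VW}) gives symplectic coordinates with $\{p_j,q_a\}=0$ near such a point. Lemma \ref{commutant} then provides $L$, and non-degeneracy means that $L(m)$ is invertible.

\subsection{Topology of $\Lambda$}

In a small box we have $\Lambda=q^{-1}(0)$, by Lemma \ref{commutant} below. In a hyperbolic block, $q^{-1}(0)$ consists of the origin, two \emph{outgoing} half-axes $\{\xi=0,\ \pm x>0\}$ and two \emph{incoming} half-axes $\{x=0,\ \pm\xi>0\}$. In a focus-focus block it consists of the origin, an outgoing punctured plane $\{\xi=0\}$ and an incoming one $\{x=0\}$. Taking products, we cut $\Lambda\cap B_\rho$ into finitely many strata, each contained in one orbit. By compactness, $\Lambda$ is a finite union of orbits.

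A \emph{branch} $c$ is a choice of a half-axis or a punctured plane in each dilating block. Let $\Sigma_c$ be the corresponding stratum. Let $H_c$ be the open set defined by the chosen inequalities $\pm x>0$ or $\pm\xi>0$ in the hyperbolic blocks. We call $c$ outgoing if all its components are.

\begin{defi}
An orbit in $\Lambda$ is a \emph{cell} if its model has no dilating block. It is a \emph{wall} if its model has exactly one. The union of the cells is $\Lambda^0$, and their number is $\nu$.
\end{defi}

The cells are the orbits that are open in $\Lambda$, and $\Lambda^0\cap B_\rho=\bigcup_c\Sigma_c$. A wall is hyperbolic or focus-focus. Near one of its points, $\Lambda$ is the union of two smooth sheets meeting along the wall. A chart calls one sheet outgoing and the other incoming, and the change $(x,\xi)\mapsto(\xi,-x)$ in the dilating block exchanges the two names.

\subsection{The classical commutant}

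The \emph{commutant} is the set of smooth functions annihilated by all the $\X_a$.

\begin{lemm}\label{commutant}
Let $f$ be in the commutant on $B_\rho$. Then, on $B_{\rho/2}$:
\begin{enumerate}
\item for each branch $c$ there is a smooth function $f^c$ with $f=f^c(q)$ on $H_c$;
\item $df=\sum L_a\,dq_a$, with the $L_a$ in the commutant.
\end{enumerate}
\end{lemm}

\begin{proof}
By symmetry, take $c$ outgoing. Restrict $f$ to the set where $x$ is fixed in the regular blocks, $x=\pm\rho/2$ in the hyperbolic ones (with the sign given by $c$), and $x=(\rho/2,0)$ in the focus-focus ones. The restriction is invariant under the elliptic rotations, so it is a smooth function $f^c$ of $q$, by Whitney's theorem on even functions. A dense subset of $H_c\cap B_{\rho/2}$ is joined to this set by trajectories in $B_\rho$. This proves 1.

For 2, work in one block, the other variables being parameters. In a non-hyperbolic block, apply 1. In a hyperbolic block, $x\partial_xf=\xi\partial_\xi f$ gives $\partial_xf=\xi L_a$ and $\partial_\xi f=xL_a$ with $L_a$ smooth. Finally $\sum_a(\X_bL_a)\,dq_a=0$, so $\X_bL_a=0$.
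\end{proof}

The functions $f^c$ may really depend on $c$, through flat terms. The next lemma is due, for germs, to Miranda and V\~u Ng\d oc \cite{MV}. We recall a proof because we need control of the domain.

\begin{lemm}\label{poincare}
Let $g_1,\dots,g_n$ be smooth on $B_\rho$, with $\X_ag_b=\X_bg_a$, and let $\rho'<\rho$. On $B_{\rho'}$ we can write $g_a=f_a+\X_aG$, with $G$ smooth and the $f_a$ in the commutant.
\end{lemm}

\begin{proof}
We treat the indices in turn, starting with the discrete ones. Suppose that $g_b=0$ for the earlier indices $b$, so that $\X_bg_a=0$. It suffices to write $g_a=f+\X_aG$ on a slightly smaller box, with $f$ in the commutant and $\X_bG=0$ for these $b$. We then replace $g_a$ by $0$ and each other $g_i$ by $g_i-\X_iG$.

Let $\psi_t$ be the flow of $q_a$. If $a$ is discrete, take $f=\frac1{2\pi}\int_0^{2\pi}g_a\circ\psi_t\,dt$ and $G=\frac1{2\pi}\int_0^{2\pi}t\,g_a\circ\psi_t\,dt$. Here $\X_if$ is the average of $\X_ag_i$, hence zero. If $a$ is regular, take $f=0$ and integrate in $x$.

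If $a$ is dilating, expand $g_a$ in Taylor series at the origin of its block. The field $\X_a$ multiplies $x^\alpha\xi^\beta$ by $|\alpha|-|\beta|$. The terms with $|\alpha|=|\beta|$ form a series in $q_a$, or in $(q_a,q_{a'})$ by rotation invariance. Its coefficients are annihilated by the $\X_i$ of the other blocks, since $\X_ig_a=\X_ag_i$. A Borel sum in $q_a$, or $(q_a,q_{a'})$, gives $f$. The other terms are removed by a rotation invariant Borel sum $G_1$.

The remainder is flat at the origin of the block. Cut it off, and split it in a rotation invariant way as $g_++g_-$, with flat functions supported in $|\xi|\le2|x|$ and $|x|\le2|\xi|$ respectively. Put
\[
G=G_1+\int_{-\infty}^0g_+\circ\psi_t\,dt-\int_0^\infty g_-\circ\psi_t\,dt .
\]
On the supports of the integrands, the block component of $\psi_t$ is $O(e^{-|t|})$. By flatness the integrals converge with all derivatives. All these operations preserve invariance under the earlier $\X_b$.
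\end{proof}

\section{Semi-classics}

The $P_j$ are classical self-adjoint operators on half-densities, with commuting spectral measures. We assume that $\sum P_j^2$ is elliptic, in its symbol class, outside a compact set. We use the standard calculus \cite{Zw,Ch}. In particular the joint spectrum is discrete near $0$, and if $A$ is the identity microlocally near $\Lambda$, then for small $E$ and $h$
\begin{equation}\label{ell}
\|u\|\le C\|Au\|+C\|(P-E)u\| .
\end{equation}
Fourier integral operators are microlocally unitary, with classical amplitudes. A \emph{symbol} in $\ve$ or $E$ is a real smooth function near $0\in\R^n$ with an expansion in non-negative powers of $h$, uniform with all derivatives.

\subsection{The microlocal normal form}

Let $\Op$ be the Weyl quantisation and $Q_a=\Op(q_a)$. We have exactly
\[
\tfrac ih[Q_a,\Op(b)]=\Op(\X_ab).
\]
By Fourier inversion and Mehler's formula, $g(Q)$ is microlocally a pseudo-differential operator. Its Weyl symbol is $\sum h^N(D_Ng)(q)$, where the $D_N$ are differential operators and $D_0$ is the identity. So every formal symbol that is a function of $q$ is the symbol of some $g(Q)$, with $g$ determined locally.

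The following is a version of the normal forms of \cite{fn,CV} that is valid in a fixed energy window.

\begin{theo}\label{nf}
For each chart there are an associated Fourier integral operator $U$ and $\R^n$-valued symbols $g^c$ such that, in a smaller box, the Weyl symbol of $U^{-1}PU-g^c(Q)$ vanishes on $H_c$ to all orders in $h$. The $g^c$ are local diffeomorphisms. The expansions of $g^c$ and $g^{c'}$ agree on the image under $q$ of the part of $H_c\cap H_{c'}$ in this box.
\end{theo}

\begin{proof}
Suppose that $U^{-1}P_jU$ has symbol $k_j+h^Nr_j+O(h^{N+1})$, with $N\ge1$ and the coefficients of $k_j$ in the commutant. Near a regular point of $q$ the $\Op(k_j)$ are functions of $Q$. By density, their commutators have zero formal symbol. Hence $[P_i,P_j]=0$ gives $\X_{p_i}r_j=\X_{p_j}r_i$.

Since $\X_{p_j}=\sum L_{ja}\X_a$ with $L$ in the commutant, Lemma \ref{poincare} applies to $L^{-1}r$. It gives $r_j=f_j-\X_{p_j}G$, with $f_j$ in the commutant and $G$ real. Replacing $U$ by $U\exp(ih^{N-1}\Op(G))$ replaces $r_j$ by $f_j$.

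We let the radii of the boxes decrease to a positive limit, and take a Borel sum. All coefficients of the symbol of $U^{-1}PU$ are then in the commutant on a fixed box. Lemma \ref{commutant} gives the $g^c$, and $dg^c(0)=L(m)+O(h)$.
\end{proof}

From now on a chart includes $U$, which we omit from the notation.

Call $\ve\in\R^n$ \emph{allowed} if $\ve_a\in h(\N+\frac12)$ for elliptic $a$, and $\ve_{a'}=hl$ with $l\in\Z$ in each focus-focus block. For such $\ve$ we define a solution $f^c_\ve$ of $(Q-\ve)f=0$ as a product over the blocks. With $\lambda=\ve_a/h$, the factor is $e^{i\lambda x}$ in a regular block and the normalised Hermite function in an elliptic block. In a dilating block it is
\[
\begin{array}{lll}
&\text{outgoing }(\sigma)&\text{incoming }(\tau)\\[2pt]
d=1:&1_{\sigma x>0}|x|^{-1/2+i\lambda}&\mathcal F_h^{-1}\big(1_{\tau\xi>0}|\xi|^{-1/2-i\lambda}\big)\\[2pt]
d=2:&|x|^{-1+i\lambda}e^{il\arg x}&\mathcal F_h^{-1}\big(|\xi|^{-1-i\lambda}e^{il\arg\xi}\big),
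\end{array}
\]
where $\mathcal F_h$ is the unitary semi-classical Fourier transform. The classical formulas for these transforms give, in one block, $f^\sigma=\sum_\tau T_{\tau\sigma}f^\tau$, with
\begin{align}
T_{\tau\sigma}&=\frac{\Gamma(\frac12+i\lambda)}{\sqrt{2\pi}}\,h^{i\lambda}\,e^{\sigma\tau(\pi\lambda/2-i\pi/4)}&&(d=1),\label{T1}\\
T_{\tau\sigma}&=(-i)^{|l|}(2h)^{i\lambda}\,\frac{\Gamma\big(\frac12(|l|+1+i\lambda)\big)}{\Gamma\big(\frac12(|l|+1-i\lambda)\big)}&&(d=2).\label{T2}
\end{align}
The matrix \eqref{T1} is unitary, with $|T_{\tau\sigma}|^2=(1+e^{-2\pi\sigma\tau\lambda})^{-1}$. The number \eqref{T2} has modulus $1$.

Let $\Pi_c$ be the product of the projectors $1_{\pm x>0}$ or $1_{\pm hD_x>0}$ that correspond to $H_c$. It commutes with $Q$. The $\Pi_\sigma$, for $\sigma$ outgoing, add up to the identity.

\begin{lemm}\label{support}
Let $R$ have a compactly supported Weyl symbol whose expansion vanishes on $H_c$. Then $\Pi_cR=\oh$ and $Rf^c_\ve=\oh$, and likewise for $R^*$.
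\end{lemm}

\begin{proof}
After a partial Fourier transform, $H_c$ is an orthant in the position variables, whose closure contains the support of $f^c_\ve$. The left and right symbols of $R$ are obtained from the Weyl symbol by applying differential operators term by term. So their expansions vanish on $H_c$ too. Use the left symbol for $\Pi_cR$ and the right symbol for $Rf_\ve^c$.
\end{proof}

\subsection{Microlocal solutions}\label{sec:sol}

All objects now depend on $(E,h)$ and possibly on other parameters. We write $a\lesssim b$ if there are a constant $C$ and a neighbourhood $\U$ of $0$ such that, for every $N$,
\[
a\le C|\log h|^Cb+C_Nh^N\qquad(E\in\U,\ h\text{ small}),
\]
uniformly in the other parameters. A \emph{state} is a family $v\in L^2(X)$ with $\|v\|\lesssim1$.

Fix a function $r\ge0$ of the parameters. A state $v$ is an \emph{$r$-solution} on an open set $\Omega\subset T^*X$ if $\|A(P-E)v\|\lesssim hr$ for every $A$ compactly microsupported in $\Omega$. We write $v=v'+O(\delta)$ on $\Omega$ if $\|A(v-v')\|\lesssim\delta$ for these $A$. We abbreviate $v=v'+O(r)$ to $v\approx v'$, and use the same notation for numbers. The germs of $r$-solutions, modulo $\approx$, form a sheaf $\LL$ on $\Lambda$.

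The neighbourhood $\U$ may depend on $A$, but not on $N$. By compactness, our global statements involve only finitely many such neighbourhoods. We shall use three elementary facts.

\emph{Ellipticity.} An $r$-solution on $\Omega$ is $O(hr)$ on $\Omega\setminus\Lambda$.

\emph{Gluing.} A section of $\LL$ near a compact set $Z\subset\Lambda$ is represented near $Z$ by one $r$-solution. Take $v=\sum A_\alpha v_\alpha$, where the $v_\alpha$ are local representatives and $(A_\alpha)$ is a subordinate microlocal partition of unity. Near a point where $v_\beta$ is defined,
\[
(P-E)v=\sum A_\alpha(P-E)v_\alpha+\sum[P,A_\alpha](v_\alpha-v_\beta)+\oh=O(hr).
\]
If $Z=\Lambda$, ellipticity then gives $\|(P-E)v\|\lesssim hr$.

\emph{Transport.} By Egorov's theorem, $e^{-it\cdot(P-E)/h}$ maps the germs of $\LL$ at $m$ to those at $\varphi_t(m)$. By Duhamel's formula, if $v$ is an $r$-solution near the arc $\varphi_{[0,1]t}(m)$, then $e^{-it\cdot(P-E)/h}v\approx v$ near $\varphi_t(m)$. So sections over invariant sets are invariant under transport.

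\medskip
Fix a chart. Let $\ve^c=(g^c)^{-1}(E)$, let $\hat\ve^c$ be a nearest allowed point, and put
\[
\delta^c=|\ve^c-\hat\ve^c|/h,\qquad u^c=|\det dg^c(\hat\ve^c)|^{-1/2}f^c_{\hat\ve^c}.
\]
After a microlocal cut-off, $u^c$ is a state. Indeed, in a dilating block the part $|x|>h$ has local $L^2$ norm $O(|\log h|^{1/2})$. The part $|x|<h$ has $L^1$ norm $O(h^{d/2})$, and a cut-off maps $L^1$ to $L^2$ with norm $O(h^{-d/2})$. By Lemma \ref{support}, $Pu^c=g^c(\hat\ve^c)u^c+\oh$ in the box. So $yu^c$ is an $r$-solution in the box whenever $|y|\lesssim1$ and $\delta^c|y|\lesssim r$.

Near $\Sigma_c$ we can use \emph{flat coordinates} $s$. They consist of $x$ in the regular blocks, $\log|x|$ in the outgoing blocks, $-\log|\xi|$ (after $\mathcal F_h$) in the incoming blocks, and the polar angle in the focus-focus blocks. Write $\ve=(\ve',\ve'')$, where $\ve''$ is the elliptic part. Then $Q=(hD_s,Q'')$, and $f^c_\ve$ is $e^{is\cdot\ve'/h}$ times Hermite functions. In this way we get a chart at each point of $\Sigma_c$. We also see that, near such a point, the norm of $u^c$ is bounded below and
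\begin{equation}\label{lip}
f^c_\ve=f^c_\eta+O(|\ve-\eta|/h)\qquad(\ve,\eta\text{ allowed}).
\end{equation}
The last estimate is trivial when the discrete components differ.

The next lemma lets us use the model operators, although $\ve^c$ depends on $c$.

\begin{lemm}\label{key}
Let $b\in C_0^\infty(B_\rho)$ and let $v$ be an $r$-solution near $\supp b$. For all $c$ and $a$,
\begin{equation}\label{key1}
\|\Pi_c\Op(b)(Q_a-\ve^c_a)v\|\lesssim hr .
\end{equation}
If $a$ is dilating, then also
\begin{equation}\label{flux}
|\langle\Op(\X_ab)v,u^c\rangle|\lesssim r .
\end{equation}
\end{lemm}

\begin{proof}
Taylor's formula for $(g^c)^{-1}$ gives $Q_a-\ve_a^c=\sum_j\mu_j(Q)(g^c_j(Q)-E_j)$ in the box, with symbols $\mu_j$ that are smooth in $E$. Hence
\[
\Op(b)(Q_a-\ve^c_a)=\sum_j\Op(b)\mu_j(Q)(P_j-E_j)+R+\oh,
\]
with $R$ as in Lemma \ref{support}. This proves \eqref{key1}, and also $|\langle\Op(b)(Q_a-\ve_a^c)v,u^c\rangle|\lesssim hr$. For dilating $a$ we have $(Q_a-\ve_a^c)u^c=0$, so $\langle(Q_a-\ve^c_a)\Op(b)v,u^c\rangle=0$. Subtracting gives \eqref{flux}.
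\end{proof}

\begin{prop}\label{branch}
Every section of $\LL$ over $\Sigma_c$ is $\approx y_cu^c$, for a number $y_c$ with $|y_c|\lesssim1$ and $\delta^c|y_c|\lesssim r$. This \emph{coefficient} is determined up to $\approx$ by the germ at any one point. It can be chosen to depend linearly on a representative.
\end{prop}

\begin{proof}
Use flat coordinates. Let $D$ be a product of compact intervals and of the full circles, regarded as a subset of $\Sigma_c$. Represent the section near $D$ by an $r$-solution $v$. Put $w=\Op(b)v$, where $b=1$ near $D$ and $\supp b$ is close to $D$.

Over the region $s\in D$, the support of $db$ does not meet $\Lambda$. By \eqref{key1} and ellipticity, $\|(Q_a-\ve_a^c)w\|\lesssim hr$ in $L^2(\{s\in D\})$ for all $a$. Expand $w$ in Hermite functions and angular Fourier modes. Every mode except that of $\hat\ve^c$ has an eigenvalue at distance at least $h/2$ from the discrete part of $\ve^c$. So $w\approx w_0$, where $w_0$ is the component on the mode of $\hat\ve^c$, and $\delta^c\|w_0\|\lesssim r$.

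Divide $w_0$ by the plane wave in the remaining variables, and apply Poincar\'e's inequality on the product of intervals. This gives $w_0\approx y_cu^c$, where $y_c$ is a mean value. Uniqueness follows from the lower bound on $u^c$. It shows in particular that $y_c$ does not depend on $D$, up to $\approx$.
\end{proof}

\begin{prop}\label{local}
An $r$-solution $v$ near the centre $m$ of a chart satisfies
\[
v\approx\sum_{\sigma\text{ outgoing}}y_\sigma u^\sigma\quad\text{near }m .
\]
In particular, a germ at $m$ that vanishes on the outgoing branches is zero.
\end{prop}

\begin{proof}
Take the box so small that $v$ is an $r$-solution on it. The sum is an $r$-solution, and $u^\sigma$ vanishes near the other outgoing branches. So we may assume that $y_\sigma\approx0$ for all outgoing $\sigma$, and we must show that $v\approx0$ near $m$.

Let $\chi\ge0$ be non-increasing on $[0,\infty)$, equal to $1$ near $0$, with small support. Let $b$ be the product of the functions $b_i=\chi(|x|)\chi(|\xi|)$ over all blocks $i$. In a dilating block, $\X_ab_a=\beta^{\rm in}-\beta^{\rm out}$, where
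\[
\beta^{\rm in}=-|\xi|\chi'(|\xi|)\chi(|x|),\qquad\beta^{\rm out}=-|x|\chi'(|x|)\chi(|\xi|).
\]
If $d=1$, we split each of these in two according to the sign of $\xi$, respectively $x$. For a branch $c$, let $\beta_c$ be the product of the corresponding pieces and of the $b_i$ of the other blocks. Its support meets $\Lambda$ only in $\Sigma_c$. In flat coordinates we see that $\langle\Op(\beta_c)u^c,u^c\rangle$ is bounded below by a positive constant. By Proposition \ref{branch} and ellipticity,
\begin{equation}\label{beta}
\Op(\beta_c)v\approx y_c\Op(\beta_c)u^c .
\end{equation}

\emph{a) All the $y_c$ are $\approx0$.} We argue by induction on the number of incoming components of $c$. Suppose that block $a$ is incoming in $c$. Let $\tilde b$ be $\beta_c$ with its factor in this block replaced by $b_a$. Then
\[
\X_a\tilde b=\beta_c+\beta_{c'}-\sum\beta_{c''},
\]
where $c'$ uses the opposite incoming half-axis (there is no such term if $d=2$), and the $c''$ are outgoing in block $a$. Apply \eqref{flux} to $\tilde b$. The term $c'$ is $\oh$ by Lemma \ref{support}. The terms $c''$ are $\approx0$ by \eqref{beta} and the induction hypothesis. Hence $y_c\approx0$.

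\emph{b) For every $\tilde b\in C_0^\infty(B_\rho)$ and every dilating $a$,}
\begin{equation}\label{hardy}
\|\Op(\tilde b)v\|\lesssim K:=\|\Op(\X_a\tilde b)v\|+r .
\end{equation}
Put $w=\Op(\tilde b)v$. For $\sigma$ outgoing, put $w_\sigma=\Pi_\sigma w$. By \eqref{key1}, $\|(Q_a-\ve_a^\sigma)w_\sigma\|\lesssim hK$. So, for $t=2|\log h|$,
\[
\|w_\sigma-e^{it(Q_a-\ve^\sigma_a)/h}w_\sigma\|\lesssim K .
\]
Let $x$ be the position variable of block $a$. The operator $e^{itQ_a/h}$ is the unitary dilation by $e^t=h^{-2}$ in $x$, and $w_\sigma$ is $\oh$ for $|x|>\rho$. Summing over $\sigma$, we get $\|1_{|x|>\rho h^2}w\|\lesssim K$.

On the other hand $w=\psi(hD_x)w+\oh$ for some $\psi\in C_0^\infty$, and $1_{|x|\le\rho h^2}\psi(hD_x)$ has norm $O(h^{d/2})$. So $\|1_{|x|\le\rho h^2}w\|\le Ch^{1/2}\|w\|+\oh$. This proves \eqref{hardy}.

\emph{c) Conclusion.} Apply \eqref{hardy} once for each dilating index, starting from $b$. Since $(\prod_a\X_a)b=\sum_c\pm\beta_c$, we find $\|\Op(b)v\|\lesssim\sum_c\|\Op(\beta_c)v\|+r$. This is $\lesssim r$ by a) and \eqref{beta}.
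\end{proof}

\begin{lemm}\label{wall}
Let $m$ lie on a wall, let $\sigma$ be outgoing and $\tau$ incoming, and evaluate $T_{\tau\sigma}$ at $\hat\ve^\sigma$. Then $u^\sigma=T_{\tau\sigma}u^\tau+O(\delta^\sigma)$ near $\Sigma_\tau$.
\end{lemm}

\begin{proof}
Put $\ve=\hat\ve^\sigma$ and $T=T_{\tau\sigma}$. Near $\Sigma_\tau$ we have $f^\sigma_\ve=Tf^\tau_\ve+\oh$. We claim that $g^\sigma-g^\tau$ and its differential at $\ve$ become $\oh$ after multiplication by $T$.

For $d=2$ this holds because $H_\sigma=H_\tau$. For $d=1$, the two expansions agree on $\{\sigma\tau\ve_a\ge0,\ \ve''\ge0\}$, by Theorem \ref{nf}. When $\sigma\tau\ve_a<0$, the difference and its differential are therefore $O(|\ve_a|^N+h^N)$ for all $N$, while $|T|\le e^{-\pi|\ve_a|/h}$. This proves the claim.

It follows that $|T|\,|g^\tau(\ve)-E|\lesssim h\delta^\sigma$, hence $|T|\,|\ve-\ve^\tau|\lesssim h\delta^\sigma$. Since $\ve$ is allowed, $|\ve-\hat\ve^\tau|\le2|\ve-\ve^\tau|$. We conclude with \eqref{lip}.
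\end{proof}

\subsection{Change of chart}

In each cell $O$ choose a point $m_O$ and a chart at $m_O$. This chart has a single branch. Let $w_O$ and $\delta_O$ be its $u^c$ and $\delta^c$, and put $w_{O,t}=e^{-it\cdot(P-E)/h}w_O$.

\begin{prop}\label{phase}
Let $c$ be a branch of any chart, and suppose that $p=\varphi_t(m_O)\in\Sigma_c$. There is a symbol $\theta(E,h)$ such that $w_{O,t}=e^{i\theta/h}u^c+O(\delta^c)$ near $p$.
\end{prop}

\begin{proof}
We have two charts at $p$ with model $Q=(hD_s,Q'')$. The first, $U_1$, is the chart at $m_O$ composed with $e^{-it\cdot P/h}$. The second, $U_2$, is given by the flat coordinates of $c$. Let $g_1,g_2$ be their symbols, and let $e^i_\ve=|\det dg_i(\ve)|^{-1/2}f_\ve$. Put $V=U_2^{-1}U_1$ and $G=(G',G'')=g_2^{-1}\circ g_1$. Then $V^{-1}QV=G(Q)$ microlocally. Only the values of $G$ for $\ve''\ge0$ matter.

\emph{a) After renumbering the elliptic blocks, $G''(\ve)=\ve''$.} The principal part of $G''(q)$ vanishes at $p$ and has $2\pi$-periodic flows near $p$. So it is an integer matrix applied to $q''$. This matrix and its inverse preserve the positive orthant, so it is a permutation, which we take to be the identity.

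Write $G''=\ve''+hR_0+h^2R_1+\cdots$. For allowed $\ve$, apply Proposition \ref{branch} in the second chart to $U_1e^1_\ve$, with $E=g_1(\ve)$ and $r=0$. It shows that $G''(\ve)$ is allowed modulo $\oh$. The allowed points become dense in $\{\ve''\ge0\}$ as $h\to0$. Hence $R_0$ is a constant integer vector, and $R_N=0$ for $N\ge1$. The lowest Hermite function gives $R_0\ge0$, and exchanging the charts gives $R_0\le0$.

\emph{b) Reduction to $G=\mathrm{id}$.} After a linear change of $s$ we may assume that $\partial_{\ve'}G'(0)=\mathrm{Id}+O(h)$. We extend $G$ from a neighbourhood of $0$ so that the maps $(1-\kappa)\,\mathrm{id}+\kappa G$, $\kappa\in[0,1]$, are diffeomorphisms, equal to the identity outside a compact set of $\ve'$. Define a unitary operator by
\[
Wf_\ve=|\det dG(\ve)|^{1/2}f_{G(\ve)} .
\]
Let $Y_\kappa$ be the vector field in $\ve'$ that generates this isotopy. Then $W$ is the propagator of the symmetrised operator $\pm s\cdot Y_\kappa(Q)$, so it is a Fourier integral operator. Moreover $We^1_\ve=e^2_{G(\ve)}$, and $V'=W^{-1}V$ commutes with $Q$.

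\emph{c) $V'=e^{iS(Q)/h}$ for a symbol $S$} (compare \cite[Section 3]{MZ}). The canonical transformation of $V'$ preserves $q$, so it commutes with the translations of $s$ and with the elliptic rotations. By Whitney's theorem, it translates $s$ and rotates the elliptic planes by amounts that are smooth functions of $q$. These amounts are the coefficients of a $1$-form in $q$, which is closed because the map is symplectic. So the map is the time-one flow of a function $S_0(q)$. Up to a constant phase, $e^{iS_0(Q)/h}V'$ is then a unitary pseudo-differential operator commuting with $Q$. By Lemma \ref{commutant} it is a function of $Q$ of modulus one.

We have shown that $U_1e^1_\eta=e^{iS(\eta)/h}U_2e^2_{G(\eta)}+\oh$ near $p$, for allowed $\eta$. Take $\eta=G^{-1}(\hat\ve^c)$, so that $U_2e^2_{G(\eta)}=u^c$. This $\eta$ is allowed, and $|\eta-g_1^{-1}(E)|\lesssim h\delta^c$. The same bound therefore holds for the distance from $\eta$ to the allowed point used in $w_O$. By \eqref{lip}, the proposition holds with $\theta=t\cdot E+S(g_1^{-1}(E))$.
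\end{proof}

\subsection{The abstract Bohr-Sommerfeld rules}

For each cell $O$, choose finitely many $\gamma\in\R^n$ that generate the stabiliser of $m_O$ modulo its identity component. Proposition \ref{phase} gives symbols $\theta_\gamma$ with $w_{O,\gamma}=e^{i\theta_\gamma/h}w_O+O(\delta_O)$ near $m_O$.

On each wall, choose a point and a chart. Each branch $c$ of this chart lies in a cell $O(c)$. Choose $t_c$ with $\varphi_{t_c}(m_{O(c)})\in\Sigma_c$, and let $\theta_c$ be the symbol given by Proposition \ref{phase}.

\begin{defi}\label{matrix}
The \emph{Bohr-Sommerfeld matrix} $\M(E,h)$ sends $x=(x_O)\in\mathbb C^\nu$ to the following list of numbers:
\begin{enumerate}
\item[(i)] $\min(1,\delta_O)\,x_O$, for each cell $O$;
\item[(ii)] $(e^{i\theta_\gamma/h}-1)\,x_O$, for each cell $O$ and each of its generators $\gamma$;
\item[(iii)] $e^{i\theta_\tau/h}x_{O(\tau)}-\sum_\sigma T_{\tau\sigma}\,e^{i\theta_\sigma/h}x_{O(\sigma)}$, for each wall and each of its incoming branches $\tau$.
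\end{enumerate}
In (iii), $\sigma$ runs over the outgoing branches of the wall, and $T_{\tau\sigma}$ is \eqref{T1} or \eqref{T2} evaluated at $\hat\ve^\sigma$.
\end{defi}

Rows (i) quantise the elliptic actions, rows (ii) quantise the cycles of the cells, and rows (iii) describe the scattering across the walls.

\begin{theo}\label{abstract}
\begin{enumerate}
\item Let $v$ be an $r$-solution near $\Lambda$, and let $x_O$ be its coefficient at $m_O$. Then $|\M x|\lesssim r$. If $x\approx0$, then $v\approx0$ near $\Lambda$.
\item If $|x|\lesssim1$ and $|\M x|\lesssim r$, there is a state $v$ with $\|(P-E)v\|\lesssim hr$ whose coefficients are $\approx x_O$.
\end{enumerate}
\end{theo}

\begin{proof}
\emph{a) Sections over the cells.} A section over $O$ is invariant under transport. By Proposition \ref{branch}, it is therefore $\approx x_Ow_{O,t}$ near $\varphi_t(m_O)$, with $\delta_O|x_O|\lesssim r$. Taking $t=\gamma$ shows that rows (ii) are $\approx0$.

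Conversely, suppose that rows (i) and (ii) are $\approx0$. We replace $x_O$ by $0$ when $\delta_O>1$, which changes it by $O(r)$. Then $x_Ow_O$ is an $r$-solution near $m_O$. Its germ is fixed by the identity component of the stabiliser, by Duhamel's formula, and by the $\gamma$'s, by (ii). So its transports define one germ at each point of $O$. By Duhamel's formula for small times, they form a section.

Thus the sections $\mathbf s$ over $\Lambda^0$ correspond to the vectors $x$ for which (i) and (ii) are $\approx0$. By Proposition \ref{local}, $\mathbf s$ has at most one extension to a germ at any point of $\Lambda$.

\emph{b) Extension across the walls.} In the chart of a wall, let $y_c$ be the coefficient of $\mathbf s$ on $\Sigma_c$. Since $\delta^c|y_c|\lesssim r$, Proposition \ref{phase} gives $y_c\approx e^{i\theta_c/h}x_{O(c)}$. By Proposition \ref{local}, the only possible extension is $\sum y_\sigma u^\sigma$. By Lemma \ref{wall}, this agrees with $\mathbf s$ on the incoming branches exactly when the rows (iii) of the wall are $\approx0$. In that case, by transport, $\mathbf s$ extends at every point of the wall. Part 1 is now proved.

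\emph{c) Extension across the other orbits.} Suppose that $\mathbf s$ extends across all walls. Take a chart at any $m\in\Lambda$. Let $y_\sigma$ be the coefficients of $\mathbf s$ on the outgoing branches, and put $w=\sum y_\sigma u^\sigma$. This is an $r$-solution in the box. We show that $w\approx\mathbf s$ on every $\Sigma_c$, by induction on the number of incoming components of $c$. For outgoing $c$ it is true by construction.

Suppose that block $a$ is incoming in $c$. Take a point of $\Sigma_c$ and replace its component in block $a$ by the origin. The resulting point $m'$ lies on a wall, so $\mathbf s$ has an extension $v'$ near $m'$. One of the two sheets at $m'$ is outgoing in block $a$. Off the wall, this sheet lies in branches with fewer incoming components than $c$, so $w-v'\approx0$ there. Proposition \ref{local} at $m'$, in a chart where this sheet is outgoing, gives $w\approx v'$ near $m'$. So $w\approx\mathbf s$ at some point of $\Sigma_c$, and then on all of $\Sigma_c$ by Proposition \ref{branch}.

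Thus $\mathbf s$ extends at every point. By uniqueness, the extensions form a section over $\Lambda$. Gluing gives the state $v$ of part 2.
\end{proof}

\subsection{The spectral problem}

Let $s_k=s_k(E,h)$ and $d_k=d_k(E,h)$ be as in the introduction. Put $S_k=\min(1,s_k)$ and $D_k=\min(1,d_k/h)$.

\begin{theo}\label{main}
There are a neighbourhood $\U$ of $0$ and a constant $C$ such that
\[
S_k\le C|\log h|^CD_k+\oh,\qquad D_k\le C|\log h|^CS_k+\oh,
\]
uniformly for $E\in\U$ and $k\ge1$.
\end{theo}

\begin{proof}
By monotonicity it suffices to consider $k\le\nu+1$.

Suppose that $r=d_k/h\le1$. Let $v$ be a unit vector in the span of the $k$ nearest joint eigenfunctions. Then $\|(P-E)v\|\le hr$. Its vector of coefficients $x$ depends linearly on $v$, and $|\M x|\lesssim r$ by Theorem \ref{abstract}. The same theorem with $r+|x|$ in place of $r$, together with \eqref{ell}, gives
\[
1\le C_1|\log h|^{C_1}(|x|+r).
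\]
If $2C_1|\log h|^{C_1}r\ge1$, then $S_k\le1\lesssim r$. Otherwise $|x|\ge(2C_1|\log h|^{C_1})^{-1}$ for all such $v$. Then $v\mapsto x$ is injective, so $k\le\nu$, and the min-max principle gives $s_k\lesssim r$.

Conversely, suppose that $k\le\nu$ and $r=s_k\le1$. Apply part 2 of Theorem \ref{abstract} to the first $k$ right singular vectors of $\M$, and extend by linearity. For each unit vector $x$ in their span we get a state $v$ with $\|(P-E)v\|\lesssim hr$ and coefficients $\approx x$. The lower bound on $w_O$ gives $1\lesssim\|v\|+r$. As before, either $1\lesssim r$, or $x\mapsto v$ is bounded below by a negative power of $|\log h|$. In the second case, the min-max principle for $\sum(P_j-E_j)^2$ gives $d_k\lesssim hr$.

In the remaining cases the right-hand side contains $D_k=1$ or $S_k=1$, and the inequality is trivial.
\end{proof}

\begin{coro}
\begin{enumerate}
\item Let $E=E(h)\in\U$. At least $k$ joint eigenvalues are $E+\oh$ if and only if $k\le\nu$ and $s_k(E,h)=\oh$.
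\item For some $C'$ and all small $h$, a ball of radius $h|\log h|^{-C'}$ centred in $\U$ contains at most $\nu$ joint eigenvalues, counted with multiplicity.
\end{enumerate}
\end{coro}

The eigenfunctions are described near each point of $\Lambda$ by Proposition \ref{local}, with $r=0$. Note also that an error $O(h^N)$ in $\M$ changes the $s_k$ by $O(h^N)$. So an approximation of $\M$ to that order locates the spectrum up to $O(h^{N+1}|\log h|^C)$.

\subsection{Regularisation of the phases}

It remains to identify the first two terms of the phases. We recall the regular theory \cite{Du,focus,CV}. On a regular part of $F^{-1}(E)$, microlocal solutions are Lagrangian states. Along a path $\ell$, the phase of their principal symbol increases by
\[
I(\ell)=\frac1h\int_\ell\alpha+\int_\ell\kappa+\frac\pi2\mu(\ell).
\]
Here $\alpha$ is the Liouville form, $\mu$ is the Maslov index, and $\kappa$ is the sub-principal form: $-\kappa(\X_{p_j})$ is the sub-principal symbol of $P_j$.

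Let $E$ stay in a compact set of regular values close to $0$. For $A\in F^{-1}(E)$ near $m_O$, let $\Phi_O(A)$ be the phase of the principal symbol of $w_O$ at $A$. Let $\ell_\gamma$ be a loop in $F^{-1}(E)$ that follows the closed trajectory given by $\gamma$. For a wall, let $\ell_{\tau\sigma}$ be a path in $F^{-1}(E)$ built as follows. It starts at a point $A$ near $m_{O(\tau)}$, follows the flow for the time $t_\tau$, crosses the box from $\Sigma_\tau$ to $\Sigma_\sigma$, and follows the flow for the time $-t_\sigma$ to a point $B$ near $m_{O(\sigma)}$. For a hyperbolic wall, this requires $\sigma\tau\ve_a^\sigma>0$.

\begin{prop}\label{reg}
If $\delta_O=0$, then $\theta_\gamma/h\equiv I(\ell_\gamma)+O(h)$ modulo $2\pi$. If $\delta^\sigma=0$ and $\ve=\ve^\sigma$, then modulo $2\pi$
\[
\frac{\theta_\tau-\theta_\sigma}h\equiv I(\ell_{\tau\sigma})+\Phi_{O(\tau)}(A)-\Phi_{O(\sigma)}(B)+\Theta+O(h),
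\]
where, with $\zeta=|\ve_{a'}|+i\ve_a$,
\[
\Theta=\frac{\ve_a\log|\ve_a|-\ve_a}h-\sigma\tau\frac\pi4\quad(d=1),\qquad
\Theta=\frac{\operatorname{Im}(\zeta\log\zeta-\zeta)-\frac\pi2|\ve_{a'}|}h\quad(d=2).
\]
\end{prop}

\begin{proof}
The state $w_{O,\gamma}$ is the continuation of $w_O$ along $\ell_\gamma$, which gives the first formula. By Proposition \ref{phase} and Lemma \ref{wall}, the continuation of $w_{O(\tau)}$ along $\ell_{\tau\sigma}$ is $e^{i(\theta_\tau-\theta_\sigma)/h}\,T_{\tau\sigma}^{-1}\,w_{O(\sigma)}$. Stirling's formula in \eqref{T1} and \eqref{T2} gives $\arg T_{\tau\sigma}\equiv\Theta+O(h)$.
\end{proof}

So $\Theta$ cancels the logarithmic singularity of the usual action, as in \cite{CV,focus}. The terms $\Phi_O$ only reflect the normalisation of the $w_O$, and cancel along closed chains of cells. When there is no discrete index, the proposition gives the first two coefficients of $\theta_\tau-\theta_\sigma$ on the side $\sigma\tau\ve_a>0$, and by continuity up to the critical values. On the other side $T_{\tau\sigma}$ decays exponentially, so that only the Taylor series along $\ve_a=0$ matters.

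\section{Examples}

To apply the rules, one lists the cells and the walls of $\Lambda$, writes the rows of Definition \ref{matrix}, and computes the phases from Proposition \ref{reg}.

\subsection{Fibres in dimension four}

For the fibres of \cite{CV}, the cells are the cylinders and the walls are the critical circles. Rows (ii) give the global quantum number of that paper, and rows (iii) give its relations at the vertices. A circle of reverse type needs no separate treatment: its two outgoing branches belong to the same cell.

If $\Lambda$ is a torus with $\nu$ pinch points, the cells are $\nu$ cylinders, and each focus-focus point gives one row (iii). With the outgoing planes chosen coherently along the chain, these rows have a non-zero solution exactly when $\prod T_{\tau\sigma}e^{i(\theta_\sigma-\theta_\tau)/h}=1$, the product being over the pinch points.

The fibre of an elliptic-hyperbolic point is a four-valent graph. Rows (iii) are the rules of \cite{CP3} for this graph. Rows (i) require the semi-classical elliptic action to lie in $h(\N+\frac12)$ on each edge that carries the solution.

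\subsection{Saddle points of full corank}

Suppose that the closed orbits in $\Lambda$ are $\nu_0$ fixed points, each with $n$ hyperbolic blocks. Suppose also that they have charts in which the matrix $L$ of \eqref{L} is diagonal and positive at the centre. When $\nu_0=1$, this is achieved by a linear change of $P$. In this situation the overdetermined system $\M x=0$ splits into square ones.

\begin{theo}
We have $\nu=2^n\nu_0$. There are commuting unitary matrices $\mathsf U_j(E,h)$, $1\le j\le n$, of size $\nu$, such that Theorem \ref{main} holds with
\[
\M x=(x-\mathsf U_1x,\dots,x-\mathsf U_nx).
\]
They are given by \eqref{U} below, modulo $\oh$. If $(e^{i\vartheta_{l,1}},\dots,e^{i\vartheta_{l,n}})$, $1\le l\le\nu$, are their joint eigenvalues, the rules become
\[
\vartheta_l(E,h)\in2\pi\Z^n+\oh,
\]
and the multiplicity is the number of indices $l$ for which this holds.
\end{theo}

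\begin{proof}
\emph{a) The orbits.} Take disjoint boxes at the fixed points. On $\Lambda$, inside a box, $\X_{p_j}$ is a constant positive multiple of $\X_j$. Every orbit $O$ has a fixed point in its closure, so it contains a stratum of some box. Let $I$ be the set of blocks that are at the origin on this stratum.

The flow parametrises the stratum injectively by an orthant of $\R^{I^c}$. So the stabiliser of $O$ is exactly $\R^I$, and $O\simeq\R^{I^c}$. The strata contained in $O$ are disjoint translated orthants, whose directions record which blocks are outgoing. By compactness, every point of $\Lambda$ enters some box in a bounded time. So bounded neighbourhoods of these orthants cover $\R^{I^c}$. Hence each direction occurs exactly once.

In particular the cells are simply connected. They are labelled by the pairs $(m,\sigma)$, with $m$ a fixed point and $\sigma$ an outgoing branch at $m$. This gives $\nu=2^n\nu_0$. Each wall has $I=\{j\}$ for some $j$, and contains exactly one stratum on which the other blocks are outgoing.

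\emph{b) The matrices.} We take the charts of the cells and the walls on these strata, using flat coordinates. Rows (i) vanish and there are no rows (ii). Let $c$ be a branch at $m$ that is incoming only in block $j$, where its sign is $\tau$. Put
\begin{equation}\label{U}
(\mathsf U_jx)_{O(c)}=e^{-i\theta_c/h}\sum_{\sigma_j=\pm}T_{\tau\sigma_j}(\ve_j^\sigma/h)\,x_{(m,\sigma)},
\end{equation}
where $\sigma$ agrees with $c$ in the other blocks. By a), each cell is $O(c)$ for exactly one such $c$. Rows (iii) are the components of the $x-\mathsf U_jx$, multiplied by phases.

The two symbols $g^\sigma$ in \eqref{U} agree to infinite order along $\ve_j=0$. If one of the two numbers $|\ve_j^\sigma|$ is at most $h^{1/2}$, the two $\ve_j^\sigma$ are equal modulo $\oh$. Otherwise they have the same sign, and the $2\times2$ block is, modulo $\oh$, diagonal or antidiagonal with entries of modulus one. In both cases the block is unitary modulo $\oh$. So is $\mathsf U_j$.

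\emph{c) Commutation.} Take $r=0$. Say that a solution has the value $z$ on a branch contained in $O$ if it equals $z\,w_{O,t}$ there. Transport preserves values. Given $x$, put $v_m=\sum_\sigma x_{(m,\sigma)}u^\sigma$ near each fixed point $m$. For $J\subset\{1,\dots,n\}$, each cell $O$ contains one branch, at some $m$, whose set of incoming blocks is $J$. Let $(V_Jx)_O$ be the value of $v_m$ on it. By Lemma \ref{wall}, $V_{\{j\}}=\mathsf U_j$ modulo $\oh$.

Consider a stratum at $m$ with block $i$ at the origin, block $j$ incoming and the other blocks outgoing. It lies in a wall. The values of $v_m$ on the two outgoing branches of this wall are components of $\mathsf U_jx$. Those on the two incoming branches are components of $V_{\{i,j\}}x$. Transport $v_m$ along the wall to the stratum where all blocks other than $i$ are outgoing. There the incoming values are obtained from the outgoing ones by $\mathsf U_i$. Hence $V_{\{i,j\}}=\mathsf U_i\mathsf U_j$ modulo $\oh$, and by symmetry $[\mathsf U_i,\mathsf U_j]=\oh$.

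\emph{d) Conclusion.} Replace each $\mathsf U_j$ by its unitary polar part. By the \L ojasiewicz inequality on the compact algebraic set $U(\nu)^n$, a further change of size $\oh$ makes these matrices commute exactly. Such changes do not affect Theorem \ref{main}. The $s_k$ are then the numbers $\big(\sum_j|1-e^{i\vartheta_{l,j}}|^2\big)^{1/2}$, in increasing order.
\end{proof}

For instance, let $n=2$ and $\nu_0=1$, and let $|E|\le h^\eta$ with $\eta>0$. All the $\ve^\sigma$ then coincide modulo $\oh$. On $\mathbb C^2\otimes\mathbb C^2$ we get
\[
\mathsf U_1=\mathsf P_1\,\big(T(\ve_1/h)\otimes\mathrm{Id}\big),\qquad
\mathsf U_2=\mathsf P_2\,\big(\mathrm{Id}\otimes T(\ve_2/h)\big),
\]
with $T$ given by \eqref{T1}. Each $\mathsf P_j$ is a permutation matrix with its non-zero entries replaced by the phases $e^{-i\theta_c/h}$. The two permutations record how the four square cells of $\Lambda$ are glued together.

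\end{document}
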